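\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}
\DeclareMathAlphabet{\curly}{U}{rsfs}{m}{n}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\V}{\curly{V}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{On the gaps between values of $\phi(n)$ and of $\sigma(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove, unconditionally, that the normalized gaps between consecutive values of
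Euler's function $\phi$ are exponentially distributed, and likewise for the
sum-of-divisors function $\sigma$. In fact, on the scale of their mean spacing, the
ranges of $\phi$ and $\sigma$ converge to two independent Poisson processes.
\end{abstract}
\maketitle

\section{Introduction}
Let $f$ be either Euler's function $\phi$ or the sum-of-divisors function $\sigma$.
Write $\V_f$ for the set of values of $f$, and $V_f(x)$ for the number of these
values in $[1,x]$. Erd\H{o}s \cite{E35} found that the totients are almost as sparse
as the primes. After work of Erd\H{o}s and Hall \cite{EH}, Maier and Pomerance
\cite{MP} and others, Ford \cite{F98} proved for both functions that
\begin{equation}\label{eq:ford}
V_f(x)\asymp\frac{x}{\log x}
\exp\bigl(C(\log_3x-\log_4x)^2+C'\log_3x-(C'+\tfrac12-2C)\log_4x\bigr).
\end{equation}
In this formula $C'=2.1769\ldots$ and $C=1/(2|\log\rho|)$, where $\rho=0.54259\ldots$
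is determined by
\[ \sum_{j\ge1}a_j\rho^j=1,\qquad a_j=(j+1)\log(j+1)-j\log j-1. \]
An asymptotic formula for $V_\phi(x)$ was recently obtained in \cite{OA1}.

Much less is known about how the values are spaced. Ford \cite[Theorem 4]{F98} found
the order of the number of values in intervals of length at least $x^{0.525}$, and
Ford and Konyagin \cite{FK} studied which integers occur infinitely often as
differences of totients. Totients in short intervals are also the subject of the
recent preprint \cite{TS}, on which we do not rely. Our concern is the distribution
on the scale of the mean gap $x/V_f(x)=(\log x)^{1+o(1)}$. For the primes, Gallagher
\cite{Ga} derived a Poisson law on this scale from the Hardy--Littlewood $k$-tuples
conjecture. Freiberg, Kurlberg and Rosenzweig \cite{FKR} did the same for sums of two
squares, under a similar conjecture.

One would also like to know how the two ranges sit relative to each other. Ford, Luca
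and Pomerance \cite{FLP} answered a question of Erd\H{o}s by showing that
$\V_\phi\cap\V_\sigma$ is infinite. Assuming a uniform $k$-tuples conjecture, Ford and
Pollack \cite{FP1} showed that the intersection has $x/(\log x)^{1+o(1)}$ elements up
to $x$, far more than independence would predict. In \cite{FP2} they proved that it
nevertheless has only $o(V_\phi(x))$ elements up to $x$.

We determine the joint distribution of the two ranges on the scale of the mean gap,
without any hypothesis on prime tuples.

\begin{thm}\label{thm:main}
Choose $y$ uniformly at random from $[0,x]$, and put
\[ \Xi_f:=\{(v-y)V_f(x)/x:\ v\in\V_f\}. \]
As $x\to\infty$, the pair $(\Xi_\phi,\Xi_\sigma)$ converges in distribution to a pair
of independent Poisson processes of intensity $1$ on the real line. In particular, for
fixed $\lambda>0$ and $k\ge0$, the probability that $(y,y+\lambda x/V_f(x)]$ contains
exactly $k$ elements of $\V_f$ tends to $e^{-\lambda}\lambda^k/k!$.
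\end{thm}

\begin{cor}
Let $v_1<v_2<\cdots$ be the elements of $\V_f$. For fixed $t_1,\dots,t_k\ge0$,
\[ \frac1{V_f(x)}\#\Bigl\{n:\ v_n\le x,\ \ v_{n+j}-v_{n+j-1}>\frac{t_jx}{V_f(x)}
\ \ (1\le j\le k)\Bigr\}\longrightarrow e^{-t_1-\dots-t_k}. \]
\end{cor}

A typical value has the shape $(p\pm1)m$ with $p$ prime and $m=x^{o(1)}$. Computing
moments, as Gallagher did, would therefore require counting prime tuples. Instead we
use a principle of Freedman \cite{Fr}: a count that is revealed in stages is nearly
Poisson if the conditional expectations of its increments are small and have a nearly
constant sum. We examine the neighborhoods of $y/D$ for many small $D$ at once, and we
reveal together all the values $v$ for which $Dv$ is the same integer. Two properties
of a typical preimage then supply the two hypotheses.

First, the preimage has a prime factor $p'$ of medium size. Exchanging small prime
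factors of $p'\pm1$ with those of $D$ moves the value to another neighborhood, provided
that the new number is again prime. An upper bound sieve shows that the successful
exchanges cannot be predicted from the values revealed earlier. This makes the
conditional expectations small. Second, the smallest prime factors of the preimage can
be varied freely. This writes the sum of the conditional expectations as an average
over dilations, which we show to be nearly constant by the method of Matom\"aki and
Radziwi{\l}{\l} \cite{MR}.

The idea of studying many dilates simultaneously is taken from work on Chowla's
conjecture and related problems \cite{Tao,HR,Pi,OA2}. Those papers exploit a function
that behaves predictably under multiplication by small primes, a property which the
indicator function of $\V_f$ lacks. Our description of typical preimages comes from
\cite{MP,F98}. The division of a preimage into an almost unique initial part and a
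tail appears, for $\phi$, in \cite{OA1}.

\subsection*{Notation}
We write $\log_k$ for the $k$-fold iterated logarithm and $P^+(n)$ for the greatest
prime dividing $n$. The number of prime factors of $n$ in $(U,T]$, with multiplicity,
is $\Omega(n,U,T)$, and their total number is $\Omega(n)$. We put $f(p)=p+\iota$, so
that $\iota=\iota_f=\pm1$, and we abbreviate $V:=V_\phi(x)\asymp V_\sigma(x)$. For a
function $G$ on $(0,\infty)$ we let $\|G\|^2=\int|G(y)|^2\,dy/y$. Lebesgue measure is
denoted by $|\cdot|$. Throughout, $x$ is large and $\eta:=10^{-8}$.

\section{Proof of Theorem \ref{thm:main}}
We begin by replacing $\V_f$ with a weighted set that has a product structure. Let
$\Psi$ be a large fixed integer, and put
\begin{gather*}
\Theta:=\log_2(100x),\qquad \Lc:=\log\Theta,\qquad
L_0:=\lfloor2C(\Lc-\log\Lc)\rfloor,\qquad L:=L_0-\Psi,\\
\theta_i:=\rho^i(1-i/L_0)\Theta,\qquad \Delta_i:=\theta_i/(L_0-i)^3 .
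\end{gather*}
Thus $\theta_i\asymp(L_0-i)\rho^{i-L_0}$. Let $q<c<R$ be the largest indices with
\[ \theta_q>\Lc^{1.98},\qquad \theta_c>3\Lc,\qquad \theta_R>1.9\log\Lc. \]
Then $L-R\to\infty$. We also put $S:=\lfloor\frac1{200}\log\Lc\rfloor$ and
\[ \Pp_1:=\{p:\ \Lc^{1/2}<\log_2p\le\Lc^{0.99}\},\qquad
   \Pp_2:=\{p:\ \Lc^{1.01}<\log p\le\Lc^{1.02}\}. \]

For $\bn=(n_1,\dots,n_L)$, set $n_0:=\Theta$ and
$s_i(\bn):=n_i-\sum_{j=1}^{L-i}a_jn_{i+j}$. An integer vector $\bn$ is a \emph{weak
type} if $|n_i-\theta_i|\le\theta_i/200$ and $s_i(\bn)\ge-\Delta_i$ for $0\le i\le L$.
It is a \emph{type} if in addition $s_i(\bn)\ge\Delta_i$ for $0\le i\le R$.

Given a prime $p$, let $n=\lfloor\log_2p\rfloor$ and $z=\exp\exp(n^{1/4})$. Following
\cite{F98}, we call $p$ \emph{normal} if $\Omega(f(p),1,z)\le2n^{1/4}$ and
\[ |\Omega(f(p),U,T)-(\log_2T-\log_2U)|<\sqrt{n^{1/4}\log_2T}\qquad(z\le U<T\le f(p)). \]
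An integer $p_0p_1\cdots p_Lr$, with the $p_i$ prime, is \emph{good} for $f$ if
\begin{enumerate}
\item $p_0>x^{0.9}$, and the numbers $n_i=\lfloor\log_2p_i\rfloor$ $(1\le i\le L)$ form a type;
\item $P^+(r)<p_L$ and $r\le\Lc$;
\item every $p_i$ with $n_i\ge\sqrt{\log\Lc}$, including $p_0$, is normal;
\item the \emph{tail} $b:=f(p_{R+1}\cdots p_Lr)$ has at least $S$ distinct prime factors in $\Pp_2$.
\end{enumerate}
For each $f$ and each tail $b$, fix one choice of $(p_{R+1},\dots,p_L,r)$ giving rise
to it. A \emph{representation} of $v$ is a good preimage of $v$ which ends with the
fixed choice for its tail. Let $w_f(v)$ be the number of representations of $v$. With
$A_i:=f(p_i)$, a representation gives
\[ v=A_0m,\qquad m=A_1\cdots A_R\,b. \]
The \emph{class} of $b$ is $\tau(b):=(f,n_{R+1},\dots,n_L)$. There are at most $\Theta$
classes, and the permitted $(p_0,\dots,p_R)$ depend on $b$ only through its class.

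Only $v\le100x$ will occur. For these the definitions give
\begin{equation}\label{eq:sizes}
\begin{gathered}
\log m\le(\log x)^{0.55},\qquad \log b\le\Lc^{1.92},\qquad \Omega(v)\le3\Theta,\\
n_q\le2\Lc^{1.98},\qquad 2.9\Lc\le n_c\le6\Lc,\qquad n_{R+1}\ge1.025\log\Lc.
\end{gathered}
\end{equation}
By normality, $A_q$ has $(1+o(1))\Lc^{0.99}$ prime factors in $\Pp_1$. Also, when
$n_i\ge\sqrt{\log\Lc}$,
\begin{equation}\label{eq:reg}
\log_2A_i\le n_i+2,\qquad |\Omega(A_i,1,\exp e^t)-\min(t,n_i)|\le n_i^{2/3}\quad(t\ge0),
\end{equation}
and here $n_i^{2/3}$ could be replaced by $O(n_i^{5/8})$.

A \emph{relaxed representation} is defined in the same way, except that $A_q$ may be
any integer satisfying \eqref{eq:reg}. Its type is regarded as part of the data, and
it is counted with weight $e^{-n_q}$. Let $w_f^*(v)$ be the weighted number of relaxed
representations of $v$.

Theorem \ref{thm:main} rests on three lemmas. The first says that $w_f$ is a faithful
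model of $\V_f$, while $w_f^*$ is spread over a much larger set.

\begin{lem}\label{lem:model}
Let $\eps>0$. If $\Psi$ is large enough, then the following hold, all values $v,v'$
being at most $100x$.
\begin{enumerate}
\item $\sum_v|w_f(v)-\one_{\V_f}(v)|\le\eps V$.
\item $\sum_vw_f(v)(w_f(v)-1)=o(V)$.
\item $\sum_vw_f^*(v)^2\ll V\exp(-\Lc^{1.95})$.
\item Let $D,D'\le\exp(\Theta^{1/5})$. The number of pairs of representations, of $v$
for $f$ and of $v'$ for $f'$, with $Dv=D'v'$ and $(f,p_0)\ne(f',p_0')$ is
$\ll V\exp(-\Theta^{0.9})$.
\end{enumerate}
\end{lem}

Let $r_f(m)$ count the permitted ways of writing $m=A_1\cdots A_Rb$. Almost all primes
are normal, so the prime number theorem gives, for fixed $0<t\le100$,
\begin{equation}\label{eq:pnt}
\sum_{v\le tx}w_f(v)\sim t\kappa_fV_f(x),\qquad
\kappa_f:=\frac{x}{V_f(x)\log x}\sum_m\frac{r_f(m)}m .
\end{equation}
By Lemma \ref{lem:model}(i), $\kappa_f=1+O(\eps)$. Since $\eps$ is arbitrary, it also
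follows that $V_f(tx)\sim tV_f(x)$. (For $\phi$ this was proved in \cite{OA1}.)

Now fix a large integer $K$, and fix sets $I_\phi,I_\sigma$, each a finite union of
bounded intervals. Choose $\Psi$ so that Lemma \ref{lem:model} holds with
$\eps=K^{-2}$. Implied constants may depend on all of these, except that in terms
$O(1/K)$ and $O(K^{-1/2})$ they depend only on the $I_f$. Put
\begin{gather*}
J:=[x,(1+1/K)x),\qquad W_f(y):=y\,(1+I_f/V_f(x)),\qquad \lambda_0:=|I_\phi|+|I_\sigma|,\\
N(y):=\sum_f\sum_{v\in W_f(y)}w_f(v),\qquad
\lambda(y):=\sum_f\sum_mr_f(m)\int_{(u+\iota)m\in W_f(y)}\frac{du}{\log u}.
\end{gather*}
Then $\lambda(y)=\lambda_0+O(1/K)$ on $J$, and by \eqref{eq:pnt} the mean of $N$ on $J$
is also $\lambda_0+O(1/K)$.

\begin{lem}\label{lem:dilate}
Let $F:=\one_J\cdot(N-\lambda)$. Then $\|F\|\ll\Theta$, and whenever $|\alpha_p|\le1$,
\[ \Bigl\|\sum_{p\in\Pp_2}\frac{\alpha_p}{p}F(p\,\cdot)\Bigr\|\ll\exp(-\Lc^{1.001}). \]
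\end{lem}

\begin{lem}\label{lem:void}
If $y\in J$ is chosen with density proportional to $y^{-2}$, then
\[ \Prob(N(y)=0)=e^{-\lambda_0}+O(K^{-1/2}). \]
\end{lem}

Let us deduce Theorem \ref{thm:main}. Each of the following changes alters the
probability in Lemma \ref{lem:void} by $O(1/K)$: making $y$ uniform on $J$; replacing
$W_f(y)$ by $y+xI_f/V_f(x)$, by \eqref{eq:pnt}; and replacing $w_f$ by $\one_{\V_f}$,
by Lemma \ref{lem:model}(i). All but $O(x/K)$ of $[0,x]$ can be tiled by boundedly many
intervals $[x',(1+1/K)x')$, and for these $x'/V_f(x')\sim x/V_f(x)$. Letting
$x\to\infty$ and then $K\to\infty$, we obtain
\[ \Prob(\Xi_\phi\cap I_\phi=\Xi_\sigma\cap I_\sigma=\emptyset)\to e^{-|I_\phi|-|I_\sigma|}. \]
Clearly also $\E\,\#(\Xi_f\cap I_f)\to|I_f|$. By Kallenberg's criterion
\cite[Proposition 16.17]{Ka}, convergence of void probabilities and of means on finite
unions of intervals implies convergence in distribution when the limit is a simple
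point process. Applied to the disjoint union of two lines, this gives the theorem.

For the Corollary, count the points of $\Xi_f\cap[0,1]$ whose next $k$ gaps exceed
$t_1,\dots,t_k$. This functional is almost surely continuous at the Poisson process.
It is bounded by $\#(\Xi_f\cap[0,1])$, which is uniformly integrable because both its
distribution and its mean converge to those of the limit. So the expectation of the
functional tends to its Poisson value $e^{-t_1-\dots-t_k}$. That expectation differs by
$o(1)$ from the quantity in the Corollary.

\subsection{Technical preliminaries}
We first record what we need from the structure theory. The numbering is that of the
2013 revision of \cite{F98}. Part (i) below follows from Theorems 10 and 16 there, part
(ii) from Theorem 1, Lemmas 3.4 and 3.7 and Corollary 3.5, and part (iii) from Lemma
2.6. For $\sigma$, see Theorem 14 there and \cite[\S2]{FP2}.

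\begin{lem}[Ford]\label{lem:ford}\leavevmode
\begin{enumerate}
\item Let $\eps>0$ and let $\Psi$ be large enough. For all but $\eps V$ of the values
$v\le100x$ of $f$, the prime factors $p_0\ge p_1\ge\cdots$ of every preimage satisfy
\[ |u_i-\theta_i|\le\frac{\theta_i}{400}\quad(i\le L+1),\qquad
\sum_{j=1}^{L-i}a_ju_{i+j}\le\Bigl(1+\frac1{10(L_0-i)^3}\Bigr)u_i\quad(i\le L-2), \]
where $u_0=\Theta$ and $u_i=\log_2p_i$ for $i\ge1$.
\item Let $g_0=1$ and $g_i=\sum_{j=1}^ia_jg_{i-j}$. Then $g_i\asymp\rho^{-i}$ and
$\Theta^L/(L!\,g_1\cdots g_L)\ll V(\log x)/x$.
\item The number of primes in $(X,2X]$ that are not normal is
$\ll\frac{X}{\log X}\exp(-\frac17(\log_2X)^{1/4})$.
\end{enumerate}
\end{lem}

We use the following standard consequence of the upper bound sieve (see \cite{HRi} or
\cite[Lemma 4]{FP1}). For $k\le3$ pairwise nonproportional linear forms with positive
leading coefficients and all coefficients at most $B$ in size, where $B\ge20$,
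\begin{equation}\label{eq:sieve}
\#\{n\le X:\ \text{all $k$ forms are prime at $n$}\}\ll X(\log_2B)^k/(\log X)^k.
\end{equation}

\begin{lem}\label{lem:pairs}
Let $r(m)\ge0$ be supported on $\log m\le(\log x)^{0.6}$, and suppose that
$\sum r(m)/m\ll V(\log x)/x$. Let $\gamma(u)$ be the sum of $r(m)$ over the solutions of
$u=f(p)m$ with $p>x^{0.9}$. Then for $x^{0.95}\le X\le100x$,
\[ \Bigl\|\sum_{u\le X,\ u\in W_f(\cdot)}\gamma(u)\Bigr\|^2
\ll\frac1V\sum_{u\le X}\gamma(u)^2+\frac{\Theta^2X^2}{x^2}. \]
The same holds if $p$ is restricted to normal primes.
\end{lem}
\begin{proof}
Expand the square. A pair $u,u'$ contributes $O(1/V)$ times its weight, and contributes
nothing unless $h=u-u'\ll X/V$. Fix $m,m'$ and $h\ne0$. Then $g=(m,m')$ divides $h$, so
$O(X/gV)$ values of $h$ occur. The solutions of $f(p)m-f(p')m'=h$ are given by two
linear forms in a parameter of size $O(Xg/mm')$. These forms are not proportional,
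since $pm=p'm'$ would force $p=p'$, $m=m'$ and $h=0$. By \eqref{eq:sieve} there are
$\ll Xg\Theta^2/(mm'\log^2x)$ solutions. Now sum over $h$, $m$ and $m'$.
\end{proof}

The next estimate loses a power of $\Theta$, but its exceptional set is very small.

\begin{lem}\label{lem:moment}
Let $\Ss$ be a set of positive integers not exceeding $\log x$. The integers $a$ with
$\Lc^{1.9}\le\log_2a\le\Lc^2$ and
\[ \#\{s\in\Ss:\ as-\iota\text{ prime}\}>\Theta^9(1+\#\Ss/\log a) \]
have reciprocal sum $\ll\exp(\Lc^2-2\Theta^3)$.
\end{lem}
\begin{proof}
Restrict $a$ to $(Q,2Q]$, and put $j=\lceil2\Theta^3\rceil$ and $z=Q^{1/j^2}$. If
$as-\iota$ is prime for $j$ given elements $s\in\Ss$, then $a$ avoids $j$ classes modulo
each prime $p\in(\log x,z]$. By the large sieve there are $O(Q/G)$ such $a$, where $G$
is the sum of $\prod_{p\mid d}j/(p-j)$ over the squarefree $d\le\sqrt Q$ composed of
these primes. Without the restriction on the size of $d$, the sum is
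$\prod(1-j/p)^{-1}$, and the weighted mean of $\log d$ is
$\sum j(\log p)/p\le\frac14\log Q$. Hence $G\ge\frac12\prod(1-j/p)^{-1}$, and there are
at most $Q(\Theta^8/\log Q)^j$ such $a$.

So if $X_a$ is the count in the lemma, then
$\sum_aj!\binom{X_a}{j}\le Q(\Theta^8\#\Ss/\log Q)^j$. When $X_a\ge2j$ we have
$j!\binom{X_a}j\ge(X_a/2)^j$. Therefore at most $Qe^{-j}$ of the $a$ are exceptional.
There are $O(\exp\Lc^2)$ dyadic ranges.
\end{proof}

\begin{lem}\label{lem:top}
Let $x^{1-\eta}\le X\le x$, and put
\[ P(t):=\sum_{\substack{X<p\le2X\\ p\text{ normal}}}(p+\iota)^{it}
-\int_X^{2X}(u+\iota)^{it}\frac{du}{\log u}. \]
If $\Uu\subset[-x,x]$ and $|\Uu|\le x^{5\eta}$, then
$(\int_{\Uu}|P(t)|^2dt)^{1/2}\ll\frac{X}{\log x}\exp(-\Theta^{1/5})$.
\end{lem}
\begin{proof}
Let $\mathcal R(u)=-\sum u^{\beta+i\gamma-1}$, summed over the zeros $\beta+i\gamma$ of
$\zeta(s)$ with $\beta>1-20\eta$ and $|\gamma|\le x^3$. The Vinogradov--Korobov region
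and the density estimate $N(\alpha,T)\ll T^{167(1-\alpha)^{3/2}}\log^{17}T$
\cite[Chapters 11, 12]{Mo} give $\mathcal R(u)\ll\exp(-(\log x)^{1/4})$ on $[X,2X]$. We
claim that for $|t|\le2x$,
\begin{equation}\label{eq:explicit}
\sum_{X<p\le2X}(p+\iota)^{it}=\int_X^{2X}(u+\iota)^{it}\frac{1+\mathcal R(u)}{\log u}\,du
+O(Xx^{-10\eta}).
\end{equation}
Apply partial summation to the explicit formula \cite[Chapter 17]{Da}, truncated at
height $x^3$. The truncation error has integral $O(X^2x^{-3}\log^2x)$ over $[X,2X]$, so
it is negligible. The function $(1+\iota/u)^{it}/\log u$ has total variation
$O(x^\eta)$. Hence a zero with $\beta\le1-20\eta$ contributes
$O(X^{1-20\eta}x^\eta/(1+|\gamma+t|))$, and \eqref{eq:explicit} follows.

Now let $G(u)=\int_{\Uu}g(t)(u+\iota)^{it}dt$, where $\int|g|^2=1$. By Plancherel,
$\int_X^{2X}|G|^2du\ll X$. Both $G$ and $|G|^2$ are superpositions, of total mass at
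most $x^{5\eta}$, of the functions in \eqref{eq:explicit}. Therefore
\[ \sum_{X<p\le2X}G(p)-\int_X^{2X}\frac{G(u)}{\log u}du\ll Xe^{-(\log x)^{1/4}},\qquad
\sum_{X<p\le2X}|G(p)|^2\ll\frac X{\log x}. \]
By Cauchy's inequality and Lemma \ref{lem:ford}(iii), the primes that are not normal
contribute $\ll\frac X{\log x}\exp(-\Theta^{1/5})$ to the first sum. The lemma follows
by duality.
\end{proof}

Finally we need a form of Freedman's principle \cite{Fr}.

\begin{lem}\label{lem:freedman}
Let $(Z_i)$ be a finite sequence of bounded nonnegative integer random variables adapted
to a filtration $(\mathcal F_i)$, and put $\bar Z_i=\E(Z_i\mid\mathcal F_{i-1})$. For
$\lambda\ge0$,
\[ \Prob\Bigl(\sum Z_i=0\Bigr)-e^{-\lambda}\ll_\lambda
\E\Bigl|\sum\bar Z_i-\lambda\Bigr|+\E\sum\bar Z_i^2+\E\sum Z_i(Z_i-1). \]
\end{lem}
\begin{proof}
The last term allows us to replace $Z_i$ by $\min(Z_i,1)$. Next replace $Z_i$ by $0$
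from the first index at which $\bar Z_i>1/2$ or $\bar Z_1+\dots+\bar Z_i>\lambda+1$. The
probability that there is such an index is bounded by a multiple of the right side. Now
$\prod(1-Z_i)/(1-\bar Z_i)$ has expectation $1$, while $\prod(1-\bar Z_i)^{-1}$ is
bounded and equals $e^\lambda+O(|\sum\bar Z_i-\lambda|+\sum\bar Z_i^2)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:model}}
We first count weak types. If $\bn$ is one and $\mathbf u\in\bn+[0,1)^L$, then
$s_i(\mathbf u)-s_i(\bn)\ll(L_0-i)^2$, which is at most $\Delta_i$ in size for large
$\Psi$. So the numbers $z_i=s_i(\mathbf u)+2\Delta_i$ are nonnegative. The recurrence
for $g_i$ and the bound $g_i\Delta_i\ll\Theta L_0^{-1}(L_0-i)^{-2}$ give
\[ \sum_{i=0}^Lg_iz_i=\Theta+2\sum_{i=0}^Lg_i\Delta_i=\Theta(1+O(1/L)). \]
The map $\mathbf u\mapsto(z_1,\dots,z_L)$ preserves volume. Thus our cubes lie in a
simplex of volume $\ll\Theta^L/(L!\,g_1\cdots g_L)$, and by Lemma \ref{lem:ford}(ii),
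\begin{equation}\label{eq:types}
\#\{\text{weak types}\}\ll V(\log x)/x.
\end{equation}
If $s_i(\bn)<\Delta_i$, then $z_i\le4\Delta_i$. This holds on a proportion
$\ll Lg_i\Delta_i/\Theta\ll(L_0-i)^{-2}$ of the simplex. Summing over $i\le R$, we see
that only $o(V(\log x)/x)$ weak types fail to be types.

By Mertens' theorem, the sum of $1/f(p)$ over $\lfloor\log_2p\rfloor=n$ is
$1+O(e^{-n})$. So for a given weak type, any product of the sums $\sum1/A_i$ $(i\ge1)$ is
$O(1)$. This remains true for relaxed representations, with their weights. Also
$\sum1/f(r)$ converges, because $P^+(r)<p_L\ll1$. We use these facts freely below.

Consider the preimages $p_0\cdots p_Lr$ in Lemma \ref{lem:ford}(i). Each has a weak
type, and $P^+(r)<p_L$. Discarding $O(x^{0.96})$ values, we may suppose that
$r\le x^{1/20}$ and $p_0>x^{0.9}$. Given the other factors, there are then
$\ll x/(f(p_1\cdots p_Lr)\log x)$ choices for $p_0$. By the preceding estimates and Lemma
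\ref{lem:ford}(iii), only $o(V)$ preimages violate conditions (i)--(iii) in the
definition of a good integer. If $p_{R+1}$ is normal, then $A_{R+1}$ has at least $S$
prime factors in $\Pp_2$, with multiplicity. The integers below $\exp(\Lc^2)$ with a
repeated prime factor in $\Pp_2$ have reciprocal sum $o(1)$, and this disposes of
condition (iv).

So for all but $(\eps+o(1))V$ values $v$, every preimage is good. For such $v$,
replacing the end of a preimage by the fixed choice for its tail gives another preimage,
and this is a representation. Since $w_f$ vanishes off $\V_f$, assertion (i) of the
lemma will follow from (ii).

The remaining assertions come from one estimate, proved by the layered sieve of
\cite{MP}, \cite[\S5]{F98} and \cite{FP1}. Let $0\le i\le R$. We claim that the weighted
number of pairs of representations of the same $v$, both ordinary or both relaxed, which
first differ in $A_i$, is
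\begin{equation}\label{eq:collide}
\ll V\exp(-\theta_i^{0.99}).
\end{equation}
We claim the same bound, with $i=0$, for the pairs in (iv). If $A_0,\dots,A_R$ all
agree, so do the tails. Thus (ii) and (iv) follow from the claim. For (iii), the pairs
with $i\le q$ contribute $\ll V\exp(-\theta_q^{0.99})$. In all other pairs, including
those with no difference, $A_q=A_q'$. The second weight then supplies an additional
factor $\sum e^{-n_q'}\le e^{-\theta_q/2}$ in the argument below. This gives (iii).

To prove \eqref{eq:collide}, put $h=L_0-i+2\ll\log\theta_i$ and $E=\theta_i^{4/5}$. Fix
the type $\bn$ of the first representation, and the entries $n_j'$ $(j\ge i)$ of the
second. Let $j^*$ be the last index with $\theta_{j^*}\ge\theta_i^{3/4}$, and put
$\xi=0.7\theta_{j^*}$. Fix the indices $i=i_0<\dots<i_{k-1}\le j^*$ at which
$(f,A_j)\ne(f',A_j')$. For given $\bn$ we have made $e^{O(h^2)}$ choices. After
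cancelling the other $A_j$ with $j\le j^*$, we are left with an equation
\[ U:=B_0\cdots B_{k-1}\,B_k\cdots B_{h-1}=B_0'\cdots B_{k-1}'\,B_k'\cdots B_{h-1}'. \]
Here $B_j=A_{i_j}$ for $j<k$. The remaining $B_j$ are the $A_j$ with $j>j^*$, the factor
$f(r)$, the factor $D$ in case (iv), and some $1$'s. All of these are at most
$\exp e^\xi$. Put $t_j=\max(n_{i_j},n'_{i_j})+2$ for $j<k$, and $t_j=\xi$ for $j\ge k$.

Count the prime factors $p$ of $U$ with $\log_2p$ between $n_{i_j}$ and $n_{i_j}'$. By
\eqref{eq:reg}, one side of the equation gives $j|n_{i_j}-n'_{i_j}|$ and the other gives
$(j+1)|n_{i_j}-n'_{i_j}|$, with errors $O(h\theta_i^{2/3})$. So
$n_{i_j}-n_{i_j}'\ll h\theta_i^{2/3}$. By \eqref{eq:reg} again, the primes
$Q_j=P^+(B_j)$ and $Q_j'=P^+(B_j')$ satisfy
\begin{equation}\label{eq:Qlarge}
\log_2Q_j,\ \log_2Q_j'\ge t_j-O(h\theta_i^{2/3})\qquad(j<k).
\end{equation}
Let $\chi$ be completely multiplicative, with $\chi(p)=1/(j+1)$ when
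$t_{j+1}<\log_2p\le t_j$ and $\chi(p)=1$ otherwise. Then \eqref{eq:reg} gives
\begin{equation}\label{eq:rankin}
1\le\chi(U)\exp\Bigl(\sum_{j<k}(j+1)\log(j+1)\,(t_j-t_{j+1})+O(E)\Bigr).
\end{equation}

There is a matrix $(u_{jl})$ of positive integers with row products $B_j$ and column
products $B_l'$. Call the entries with $\max(j,l)=\ell$ the $\ell$th hook; they are at
most $\exp e^{t_\ell}$. We sum $\chi(U)/U=\prod\chi(u_{jl})/u_{jl}$ over the hooks
$0,1,2,\dots$ in turn, holding the later hooks fixed. In the $j$th hook, where $j<k$, we
use only the primality of $B_j-\iota_f$ and $B_j'-\iota_{f'}$. These conditions involve
no earlier hook.

By \eqref{eq:Qlarge}, $Q_j$ divides an entry of the $j$th hook in row $j$, and $Q_j'$
divides one in column $j$. Suppose that both entries are $u_{jj}$. Then $Q_j=Q_j'$, and
we sum over this prime using \eqref{eq:sieve} with three forms. These are
nonproportional because $(f,B_j)\ne(f',B_j')$. Otherwise one of the two primes lies in
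an off-diagonal entry, and so occurs in only one of the two conditions. We sum over that
prime first and then over the other, using \eqref{eq:sieve} with two forms each time. In
either case the sums over $Q_j,Q_j'$ give $\exp(-2t_j+O(h\theta_i^{2/3}))$. If $i_j=q$
and the representations are relaxed, the two weights give this factor instead.

Each of the $2j+1$ entries of the hook, with these primes removed, contributes at most
\[ \prod_{\log_2p\le t_j}\Bigl(1-\frac{\chi(p)}p\Bigr)^{-1}
=\exp\Bigl(\sum_{l=j}^{k-1}\frac{t_l-t_{l+1}}{l+1}+\xi+O(h)\Bigr). \]
The hooks with $j\ge k$ contribute $e^{O(h^2\xi)}$ in all. Since
$\sum_{j\le l}(2j+1)=(l+1)^2$, it follows from \eqref{eq:rankin} that the weighted sum
of $1/U$ is at most $e^{T+O(E)}$, where
\begin{align*}
T&=\sum_{j<k}(j+1)(1+\log(j+1))(t_j-t_{j+1})-2\sum_{j<k}t_j\\
 &=-t_0+\sum_{j=1}^{k-1}a_jt_j+O(E)\le-s_i(\bn)+O(E)\le-\Delta_i+O(E).
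\end{align*}
In the last line we used $n_{i_j}\le n_{i+j}$.

If $i\ge1$, the common prime $p_0$ can be chosen in $\ll x/(m\log x)$ ways. If $i=0$, we
count the primes $Q_0$ by \eqref{eq:sieve}, subject to $Dv\le100Dx$, in place of summing
their reciprocals. This multiplies the bound by $e^{O(E)}x/\log x$. So each type $\bn$
contributes $\ll(x/\log x)\exp(-\Delta_i+O(E))$, and \eqref{eq:collide} follows from
\eqref{eq:types}.

\subsection{Proof of Lemma \ref{lem:dilate}}
Split the sums and integrals defining $N-\lambda$ into \emph{pieces}, by fixing $f$, the
type, and dyadic ranges
\[ p_0\text{ (or $u$)}\in(X,2X],\qquad A_c\in(Y,2Y],\qquad m/A_c\in(Z,2Z]. \]
Let $F_0$ be the sum of the $O(\log^3x)$ pieces with $x/20\le XYZ\le3x$. Then
$F=\one_JF_0$. By Lemmas \ref{lem:model} and \ref{lem:pairs}, $\|F_0\|\ll\Theta$. This
proves the first assertion.

Divide $\Pp_2$ into blocks $(Q,(1+\delta)Q]$, where $\delta=\exp(-\Lc^{1.005})$. For
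each $y$, the condition $py\in J$ cuts through at most two blocks. By Cauchy's
inequality, the square of their contribution is $\ll\delta\sum_p|F_0(py)|^2/p$, which is
acceptable. There are at most $\Lc^2/\delta$ blocks, so it is enough to prove for each
block that
\begin{equation}\label{eq:block}
\Bigl\|\sum_p\frac{\alpha_p}pF_0(p\,\cdot)\Bigr\|\ll\Theta Q^{-\eta}+\exp(-\Theta^{1/5}).
\end{equation}

We apply Plancherel's theorem to the transform $\widehat G(t)=\int G(y)y^{it}dy/y$. The
function in \eqref{eq:block} has a transform of modulus $|B(t)\widehat F_0(t)|$, where
$B(t)=\sum\overline{\alpha_p}\,p^{-1+it}$ and $|B(t)|\le1$. Within a piece, $p_0$ and
$p_c$ vary independently of each other and of the remaining factors. So the transform
of a piece is
\[ \psi_f(t)P(t)P_c(t)P_*(t),\qquad\psi_f(t)\ll\min(1/V,1/|t|). \]
Here $P$ is as in Lemma \ref{lem:top}, $P_c(t)=\sum A_c^{it}$, and
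$P_*(t)=\sum(m/A_c)^{it}$. By \eqref{eq:types},
\begin{equation}\label{eq:pieces}
\sum_{\text{pieces}}\frac X{\log x}P_c(0)P_*(0)\ll V.
\end{equation}
The integral in $P(t)$ is $O(X/(|t|\log x))$, so it is negligible when $|t|>x^\eta$. We
shall use the mean value theorem
$\int_{-T}^T|\sum_{n\le U}c_nn^{it}|^2dt\ll(T+U)\sum|c_n|^2$. Together with
$\sum w_f(v)^2\ll V$, it gives $\int_{|t|>x}|\widehat F_0|^2dt\ll V/x$. The points with
$|B(t)|\le Q^{-\eta}$ contribute $O(\Theta Q^{-\eta})$ to \eqref{eq:block}. There remains
\[ \mathcal T:=\{t:\ |t|\le x,\ |B(t)|>Q^{-\eta}\}, \]
which we treat one piece at a time.

By \eqref{eq:sizes}, $\Theta^2\le\log Y\le\Theta^7$. Let $\Uu$ consist of the
$t\in[-x,x]$ with $|t|\le x^\eta$ or $|P_c(t)|>Y^{1-2\eta}$. Take
$j=\lceil\log x/\log Y\rceil$. Since $\Omega(A_c)\le7\Lc$, the polynomial $P_c^j$ has
length $x^{1+o(1)}$ and coefficients at most $j^{7\Lc j}=x^{o(1)}$. The mean value
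theorem therefore gives $|\Uu|\le x^{4\eta+o(1)}$. By Lemma \ref{lem:top} and
\eqref{eq:pieces}, the sets $\Uu$ for all the pieces contribute
$\ll\exp(-\Theta^{1/5})$ to \eqref{eq:block}.

On $\mathcal T\setminus\Uu$, take instead $j=\lceil\log Y/\log Q\rceil$, and let $P_0$ be
the sum over primes in $P$. Then
\[ \int_{\mathcal T\setminus\Uu}|P_0P_cP_*|^2dt
\le Y^{2-4\eta}Q^{2\eta j}\int_{-x}^x|B^jP_0P_*|^2dt. \]
Since $\log Q\gg\Lc^{1.01}$ and $\log j\ll\Lc$, each of $Q$, $2^j$ and $j!$ is
$Y^{o(1)}$. The coefficients of $P_0P_*$ are at most $(R+2)^{3\Theta}=Y^{o(1)}$. Hence
$B^jP_0P_*$ has length $xY^{o(1)}$, and its $n$th coefficient is at most $Y^{-1+o(1)}$
times the number of divisors of $n$. The right side above is therefore at most
$x^2Y^{-2\eta+o(1)}$. As $Y^\eta$ exceeds every power of $\log x$, this is negligible,
and \eqref{eq:block} follows.

\subsection{Proof of Lemma \ref{lem:void}}
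Let $M=\lfloor\Theta^{1/10}\rfloor$. For $j=1,2$, let $\Dd_j$ be the set of products of
$M$ distinct primes from $\Pp_j$, and let $H_j=\sum_{p\in\Pp_j}1/p$. These primes exceed
$M^3$, so
\begin{equation}\label{eq:Dsum}
\sum_{D_j\in\Dd_j}\frac1{D_j}\sim\frac{H_j^M}{M!}.
\end{equation}
From now on $D=D_1D_2$ with $D_j\in\Dd_j$. Thus $D\le\exp(\Theta^{1/5})$.

Call $D$ \emph{active} at $y>0$ if $y/D\in J$. The set of active $D$ is constant on each
\emph{cell} $[jx/K,(j+1)x/K)$. Define
\[ \Zz:=\sum_D\frac1D\int_J\frac{dy}{y^2},\qquad
\langle X\rangle:=\frac1\Zz\int X(y)\frac{dy}{y^2},\qquad
\E X_D:=\Bigl\langle\sum_{D\text{ active}}X_D\Bigr\rangle. \]
Then $\E$ is the expectation for a probability measure on pairs $(y,D)$. Under this
measure $y/D$ is independent of $D$, and it has the distribution in the lemma. We shall
often use that $\int_{n\in W_f(y)}dy/y^2\ll1/(nV)$.

\smallskip\noindent\emph{The filtration.}
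A \emph{point} at $y$ is a triple $(f,p_0,\omega)$ such that
$f(p_0)\omega=Dv\in W_f(y)$ for some active $D$ and some $v$ having a representation
that begins with $p_0$. Its \emph{position} is $f(p_0)\omega$. Its \emph{label} is
$(f,\omega)$, usually written $\omega$. For a tail $b$ belonging to the same $f$, let
$E_\omega(b,D)$ be the number of permitted ways of writing
\begin{equation}\label{eq:way}
\omega=Db\,A_1\cdots A_R .
\end{equation}
Let $E^*_\omega(b,D)$ be the corresponding weighted count with $A_q$ relaxed. For tails
of the other function both are $0$. Note that both counts depend on $(b,D)$ only through
$\tau(b)$ and $bD$. For active $D$, the sum of $E_\omega(b,D)$ over all $b$ and all
points is $N(y/D)$. Put $\mu(\omega)=\sum_{D\text{ active}}\sum_bE_\omega(b,D)$.

Delete every point which shares its position with another point. By Lemma
\ref{lem:model}(iv), this lowers $\E N(y/D)$ by $\ll\exp(\Theta^{1/5}-\Theta^{0.9})$.
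Also delete all points at $y$ if $\sum_{D\text{ active}}N(y/D)>(\log x)^{1/3}$. By
Cauchy's inequality and Lemma \ref{lem:dilate}, this costs
$\ll(\log x)^{-1/3}\exp(\Theta^{1/5})\Theta^2=o(1)$.

List the labels of the remaining points as $\omega_1,\omega_2,\dots$, \emph{in order of
decreasing $\mu$}, breaking ties by a fixed rule. There are at most $(\log x)^{1/3}$ of
them. Quantities attached to an index beyond the end of the list are $0$. Let
$\mathcal F_i$ be generated by the cell and by $\omega_1,\dots,\omega_i$. A bar over a
quantity with index $i$ denotes its conditional expectation given $\mathcal F_{i-1}$,
for the measure $dy/y^2$. Given the cell, $D$ is independent of $y$, so adjoining $D$ to
the filtration does not change these conditional expectations. Write
$E_i=E_{\omega_i}$ and $E_i^*=E^*_{\omega_i}$, and put
\[ N'_D:=\sum_i\sum_bE_i(b,D),\qquad \bar N_D:=\sum_i\sum_b\bar E_i(b,D). \]
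For active $D$ we have $N'_D\le N(y/D)$, and $\E N_D'=\E N(y/D)+o(1)$.

\smallskip\noindent\emph{The labels avoid small predictable sets.}
Fix a cell, and let $o_1,\dots,o_n$ be possible labels, with $n\le(\log x)^{1/3}$. We
claim that within the cell,
\begin{equation}\label{eq:kub}
\Prob(\omega_1=o_1,\dots,\omega_n=o_n)\le\prod_{i=1}^n\frac{e^{O(\Theta^2)}}{o_i}.
\end{equation}
Indeed, the positions are $\lfloor y\rfloor+h_i$ with distinct $|h_i|\le\log^2x$, and
$o_i$ divides the $i$th position. Let $o_i^+$ be the part of $o_i$ composed of primes
exceeding $2\log^2x$. The $o_i^+$ must be pairwise coprime, and by \eqref{eq:sizes} their
product is at most $\sqrt x$. So for given $h_i$, the probability is
$\ll\prod1/o_i^+$. Since $\Omega(o_i)\le4\Theta$, we have
$o_i/o_i^+\le e^{O(\Theta^2)}$. Summing over the $h_i$ proves \eqref{eq:kub}.

Now suppose that $\mathcal B_i$ is a set of labels, determined by $\mathcal F_{i-1}$,
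whose reciprocal sum is at most $e^{-\Theta^3}$. Call $i$ \emph{bad} if
$\omega_i\in\mathcal B_i$. Sum \eqref{eq:kub} over $o_n,o_{n-1},\dots,o_1$ in this order.
We find that the probability of at least $n/\Lc$ bad indices among the first $n$ is at
most $\exp(O(n\Theta^2)-n\Theta^3/\Lc)$. So outside an event of probability
$e^{-\Theta^2}$, every initial segment of the list has a proportion less than $1/\Lc$ of
bad indices. Since $\mu(\omega_i)$ is decreasing, partial summation then gives
$\sum_{i\text{ bad}}\mu(\omega_i)\le\Lc^{-1}\sum_i\mu(\omega_i)$. On the exceptional
event we use $\sum_i\mu(\omega_i)\le(\log x)^{1/3}$. Hence
\begin{equation}\label{eq:bad}
\Bigl\langle\sum_{i\text{ bad}}\mu(\omega_i)\Bigr\rangle=o(1).
\end{equation}

\smallskip\noindent\emph{Comparison with the relaxed count.}
In \eqref{eq:way} write $A_q=as$, where $s$ is the part of $A_q$ composed of primes from
$\Pp_1$, and put $d=D_1s$. The \emph{bundle} of this factorization is the list
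consisting of $f$, $\bn$, $b$, $D_2$, $a$, $d$ and the $p_j$ with $1\le j\le R$,
$j\ne q$. Thus a bundle forgets only how $d$ is split. Let $\nu(\omega)$ be the number of
bundles containing a factorization of $\omega$ with $D$ active.

There are very few bundles. Given a bundle, the position lies in $[x/2,x\log x]$, so
$\sum1/p_0\ll\Theta/\log x$. Also $\sum1/a\ll\exp(2\Lc^{1.98})$. By \eqref{eq:types},
\[ \Bigl\langle\sum_i\nu(\omega_i)\Bigr\rangle\ll
\Theta\exp(2\Lc^{1.98})\,\frac{\sum1/d}{\sum1/D_1}. \]
Each $d$ is composed of at least $M+\frac12\Lc^{0.99}$ primes from $\Pp_1$. Rankin's
method with the weight $(M/H_1)^{\Omega(d)}$ gives
$\sum1/d\ll e^M(H_1/M)^{M+\Lc^{0.99}/2}$. So by \eqref{eq:Dsum} and Stirling's formula,
\begin{equation}\label{eq:bundles}
\Bigl\langle\sum_i\nu(\omega_i)\Bigr\rangle\ll\exp(-\Lc^{1.99}/30).
\end{equation}

Put $\Lambda=\Theta^{10}$, and let $\Gg$ be any set of pairs $(b,D)$ with $D$ active. We
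claim that outside a set of labels with reciprocal sum at most $e^{-\Theta^3}$,
\begin{equation}\label{eq:key}
\sum_{\Gg}E_\omega(b,D)\le\Lambda\sum_{\Gg}E_\omega^*(b,D)+\Lambda\nu(\omega).
\end{equation}
For each of the at most $\log x$ choices of $(f,b,D_2,d)$, apply Lemma \ref{lem:moment} to
\[ \Ss=\{s:\ s\mid d,\ d/s\in\Dd_1,\ (b,D_2d/s)\in\Gg\}. \]
Exclude every label $\omega\le x$ divisible by an exceptional $a$. The excluded labels
have reciprocal sum $\ll(\log x)^2\exp(\Lc^2-2\Theta^3)$. For any other label, a bundle
contributes at most $\Lambda(1+e^{-n_q}\#\Ss)$ to the left side of \eqref{eq:key},
because $\log a\gg e^{n_q}$. On the other hand, for every $s\in\Ss$ the integer $as$
satisfies \eqref{eq:reg}, since it arises from a normal $A_q$ by exchanging
$O(\Lc^{0.99})$ primes of $\Pp_1$. So the bundle contributes $e^{-n_q}\#\Ss$ to
$\sum_\Gg E^*_\omega$. Different bundles give different relaxed factorizations, because
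$as$ determines $a$ and $s$. This proves \eqref{eq:key}.

We apply \eqref{eq:key} to $\omega_i$, with the $\mathcal F_{i-1}$-measurable set
\[ \Gg_i:=\{(b,D):\ D\text{ active},\ \bar E_i(b,D)>2\Lambda\bar E_i^*(b,D)\}, \]
and we let $\mathcal B_i$ be the set of excluded labels. By the definition of $\Gg_i$,
the first term on the right of \eqref{eq:key} has at most half the expectation of the
left side. Hence by \eqref{eq:bad} and \eqref{eq:bundles},
\begin{equation}\label{eq:Gsmall}
\Bigl\langle\sum_i\sum_{\Gg_i}E_i(b,D)\Bigr\rangle\le
2\Lambda\Bigl\langle\sum_i\nu(\omega_i)\Bigr\rangle
+2\Bigl\langle\sum_{i\text{ bad}}\mu(\omega_i)\Bigr\rangle=o(1).
\end{equation}

\smallskip\noindent\emph{The increments are small.}
For a tail $b$, let $s_b$ be the product of its $S$ smallest distinct prime factors in
$\Pp_2$. For active $D$, put
\[ Z_i:=\sum_{\substack{b:\ (b,D)\notin\Gg_i\\ (s_b,D_2)=1}}E_i(b,D),\qquad
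G_D:=\sum_i\bar Z_i . \]
For a given $b$, the probability that $(s_b,D_2)>1$ is $\ll SM\exp(-\Lc^{1.01})$. As $D$
is independent of $y/D$, it follows from \eqref{eq:Gsmall} that
\begin{equation}\label{eq:close}
\E\Bigl|N(y/D)-\sum_iZ_i\Bigr|=o(1),\qquad\E G_D=\lambda_0+O(1/K).
\end{equation}
Let $v_i$ be the position of the $i$th point divided by $D$. The $v_i$ are distinct, and
each lies in the corresponding $W_f(y/D)$. We have $Z_i\le w_f(v_i)$ and
$\sum_bE_i^*(b,D)\le w_f^*(v_i)$, where the weights vanish at nonintegers. Also
$\bar Z_i\le2\Lambda\sum_b\bar E_i^*(b,D)$. Lemma \ref{lem:model}(ii), (iii) and Jensen's
inequality now give
\begin{equation}\label{eq:small}
\E\sum_iZ_i(Z_i-1)=o(1),\qquad\E\sum_i\bar Z_i^2\ll\Lambda^2\exp(-\Lc^{1.95})=o(1).
\end{equation}

\smallskip\noindent\emph{Their sum is nearly constant.}
Put $F_D(y)=\bar N_D-N'_D+F(y/D)$ if $D$ is active, and $F_D(y)=0$ otherwise. We shall
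prove that
\begin{equation}\label{eq:orth}
\E\,G_DF_D=o(1).
\end{equation}
This will finish the proof. Indeed, $0\le G_D\le\bar N_D\le\lambda(y/D)+F_D$, because
$N_D'\le N(y/D)$. So \eqref{eq:close} and \eqref{eq:orth} give
$\E G_D^2\le\lambda_0^2+O(1/K)$, and hence $\E(G_D-\lambda_0)^2=O(1/K)$. The lemma then
follows from Lemma \ref{lem:freedman}, \eqref{eq:close} and \eqref{eq:small}.

Since $\bar E_i$ and $\bar E_i^*$ depend only on $\tau(b)$ and $bD$, so does
\[ \Gamma(\tau(b),bD):=\sum_i\bar E_i(b,D)\,\one\{\bar E_i(b,D)\le2\Lambda\bar E_i^*(b,D)\}. \]
We have $G_D=\sum_{(s_b,D_2)=1}\Gamma(\tau(b),bD)$. Write $b=b_0s$ with $s=s_b$, and now
let $d=D_2s$. This is a product of $n=M+S$ distinct primes of $\Pp_2$. Fix $b_0$, $D_1$,
the class $\tau$, and a dyadic range $(Y,2Y]$ for $s$. Let $\Ss$ be the set of $s$ that
can then occur, and put $g=b_0D_1d$. The corresponding part of \eqref{eq:orth} is
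\begin{equation}\label{eq:part}
\frac1\Zz\sum_d\int_{\mathcal Y_d}\Gamma(\tau,g)\,\Phi_d\,\frac{dy}{y^2},\qquad
\Phi_d:=\sum_{s\mid d,\ s\in\Ss}F_{D_1d/s}.
\end{equation}
Here $\mathcal Y_d$ is the union of the cells on which one of these $D_1d/s$ is active.
On $\mathcal Y_d$ we have $y\asymp xD_1d/Y$.

We first bound $\Gamma$. For nonnegative adapted $X_i$, orthogonality of martingale
differences shows that the $L^2$ norm of $\sum\bar X_i$ is at most twice that of
$\sum X_i$. Apply this to $X_i=E_i^*$ on each cell. Let $\gamma(u)$ be the weighted number
of relaxed factorizations $u=A_0\cdots A_R$ permitted by the class $\tau$, and put
$X=3x/(b_0Y)$. On $\mathcal Y_d$, the sum $\sum_iX_i$ is at most the sum of $\gamma(u)$
over $u\le X$ with $u\in W_f(y/g)$. Moreover $\gamma(u)\le w_f^*(b_0su)$ for any fixed
$s\in\Ss$. By Lemma \ref{lem:pairs}, Lemma \ref{lem:model}(iii) and the bound
$\log b\le\Lc^{1.92}$,
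\begin{equation}\label{eq:Gamma}
\|\one_{\mathcal Y_d}\Gamma(\tau,g)\|^2\ll
\Lambda^2\Bigl(\exp(-\Lc^{1.95})+\frac{\Theta^2}{(b_0Y)^2}\Bigr)\ll\Bigl(\frac{\Lambda\Theta}{b_0Y}\Bigr)^2.
\end{equation}

Next we bound $\Phi_d$ on average. Choose $\pi_1,\dots,\pi_n$ independently from $\Pp_2$,
each prime $p$ having probability $1/(pH_2)$. Let $d$ be their product. For an
$S$-element set $T\subset\{1,\dots,n\}$, let $s_T=\prod_{j\in T}\pi_j$. For squarefree
$d$, write $\Phi_d=\Phi_d'+\Phi_d''$, where the first part comes from $\bar N_D-N_D'$
and the second from $F$.

By dilation invariance, $\|\Phi_d''\|=\|\sum_T\one_{\Ss}(s_T)F(s_T\,\cdot)\|$. Average the
square of the right side over all choices of the $\pi_j$. A term with $T=T'$ is
$O(\Theta^2)$. For $T\ne T'$, average first over one $\pi_j$ with $j\in T\setminus T'$.
By Lemma \ref{lem:dilate} and Cauchy's inequality, the term is
$\ll\Theta\exp(-\Lc^{1.001})$.

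The function $\Phi_d'$ is a sum of martingale differences, with one term for each point.
Let $w=w_\phi+w_\sigma$, restricted to $[1,100x]$. By orthogonality,
\[ \|\Phi_d'\|^2\ll\frac1V\sum_{T,T'}\ \sum_{v/s_T=v'/s_{T'}}w(v)w(v')
\le\frac1V\sum_{T,T'}\ \sum_{v:\ s_T\mid vs_{T'}}w(v)^2. \]
A term with $T=T'$ is $O(1)$. If $j\in T\setminus T'$, the last condition forces
$\pi_j\mid v$. For a given $v$ this has probability at most $3\Theta\exp(-\Lc^{1.01})$.

Since $\binom nS\ge(M/S)^S$ exceeds every fixed power of $\Theta$, we conclude that the
mean of $\|\Phi_d\|$, counted as $0$ when $d$ is not squarefree, is
$\ll\binom nS\Theta^{-20}$. By \eqref{eq:Dsum} and the bound $H_2^S/S!\le e^{H_2}\le\Lc$,
\[ \sum_d\frac{\|\Phi_d\|}d\ll\frac{H_2^n}{n!}\binom nS\Theta^{-20}
\ll\Theta^{-19}\sum_{D_2}\frac1{D_2}. \]
By Cauchy's inequality and \eqref{eq:Gamma}, the expression \eqref{eq:part} is
\[ \ll\frac1\Zz\sum_d\frac{Y}{xD_1d}\cdot\frac{\Lambda\Theta}{b_0Y}\,\|\Phi_d\|
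\ll\frac{\Theta^{-8}}{b_0D_1\sum1/D_1}. \]
Finally we sum over $D_1$, over $b_0\le\exp(\Lc^2)$, over at most $\Theta$ classes
$\tau$, and over $O(\Lc^2)$ values of $Y$. The total is $O(\Theta^{-7}\Lc^4)=o(1)$. This
proves \eqref{eq:orth}, and with it Lemma \ref{lem:void} and Theorem \ref{thm:main}.

\medskip
{\bf Remarks.} Theorem \ref{thm:main} asserts convergence in distribution. Because
$o(V)$ values are discarded, we make no claim about the second and higher moments of the
counts. The argument proves no case of the prime $k$-tuples conjecture: prime tuples
enter it only through upper bounds. For the same reason that it ignores sets of size
$o(V)$, the independence in Theorem \ref{thm:main} is compatible with the large number of
common values predicted in \cite{FP1}.

\end{document}
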